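\documentclass{amsart}

\usepackage{amssymb}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}
\newtheorem*{ml}{Main Lemma}
\newtheorem{lem}{Lemma}[section]
\newtheorem{pro}{Proposition}[section]
\theoremstyle{definition}
\newtheorem{defi}{Definition}[section]
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb C}
\newcommand{\D}{\mathbb D}
\newcommand{\Z}{\mathbb Z}
\newcommand{\St}{\mathbb S}
\newcommand{\ee}{\mathbf e}
\newcommand{\cC}{\mathcal C}
\newcommand{\HD}{\operatorname{HD}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\begin{document}

\title[Julia sets with typical rotation domains]{On the dimension of Julia sets with typical rotation domains}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
McMullen proved that a quadratic Julia set with a Siegel disk of bounded type has Hausdorff dimension less than two. We prove that for almost every rotation number the opposite holds, in every degree and with no assumption on the critical orbits. Every rational map having a Siegel disk or a Herman ring with such a rotation number has a Julia set of Hausdorff dimension two. In fact its hyperbolic dimension is two, and the same is true for meromorphic functions with finitely many singular values, for instance for $e^{2\pi i\theta}\sin z$.
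\end{abstract}

\maketitle

\section{Introduction}

Parabolic implosion was turned into a tool for producing Julia sets of large dimension by Shishikura \cite{Sh2}. We begin by recalling his construction.

A compact subset $\Lambda$ of the domain of a holomorphic map $T$ is \emph{hyperbolic} if $T(\Lambda)\subset\Lambda$ and some iterate of $T$ expands the spherical metric on $\Lambda$. The \emph{hyperbolic dimension} $\HD(T)$ is the supremum of the Hausdorff dimensions of such sets. It is a lower bound for the Hausdorff dimension of the Julia set, and it is lower semicontinuous in $T$. Roughly speaking, Shishikura perturbs a parabolic map twice. After the first perturbation, the return map to an \'Ecalle cylinder has a parabolic fixed point at one end. After the second, the return map to the next cylinder has a repelling end. Near this end the inverse branches form a planar lattice. From it one gets about $R^2$ disjoint branches whose derivatives are about $1/R$, up to a power of $\log R$. So $\HD$ is close to $2$. By a Baire argument, the Julia set of $P_\theta(z)=e^{2\pi i\theta}z+z^2$ has dimension two for a residual set of $\theta$.

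This says nothing about Lebesgue typical $\theta$. The dimension of the Julia set of $P_\theta$ is less than two if $\theta$ is of bounded type \cite{Mc2}, and equals two if $\theta$ is of sufficiently high type and not a Herman number \cite{CDY}. Both classes have measure zero. For almost every $\theta$, Petersen and Zakeri \cite{PZ1} showed by trans-quasiconformal surgery that this Julia set has zero area. Zhang \cite{Zh1} extended the surgery to premodels without free critical points, and in particular to the sine family. He later described the boundaries of typical polynomial Siegel disks \cite{Zh2}. In both papers the free critical points are the main obstacle. It is natural to ask the following.

Q1. For typical $\theta$, is the dimension of the Julia set of a rational map with a Siegel disk of rotation number $\theta$ independent of what the critical orbits do?

Q2. What happens for Herman rings?

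Q3. The Julia set of $e^{2\pi i\theta}\sin z$ always has positive area \cite{Mc1}. What is its hyperbolic dimension for typical $\theta$?

We answer the three questions together. Write $\theta=[a_1,a_2,\dots]$ for the continued fraction expansion.

\begin{thm}\label{thm1}
Let $f$ be a rational map of degree at least two, or a transcendental meromorphic function with finitely many singular values. Suppose that $f$ has a Siegel disk or a Herman ring of period $p$ and rotation number $\theta$. Let $s$ be the number of singular values of $f^p$. If
\begin{equation}\label{arith}
\limsup_{n\to\infty}\ \min\{a_{n+1},\dots,a_{n+2s+1}\}=\infty,
\end{equation}
then $\HD(f)=2$.
\end{thm}

\begin{thm}\label{thm2}
For almost every $\theta\in(0,1)$ the following hold.
\begin{itemize}
\item[1.] Every rational map with a Siegel disk or a Herman ring of rotation number $\theta$ has a Julia set of Hausdorff dimension two. At such a map, the Hausdorff dimension of the Julia set is a continuous function on the space of rational maps of the same degree.
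\item[2.] Every transcendental meromorphic function with finitely many singular values and with such a rotation domain has hyperbolic dimension two. This applies to $e^{2\pi i\theta}\sin z$, $e^{2\pi i\theta}(e^z-1)$ and $e^{2\pi i\theta}\tan z$.
\end{itemize}
\end{thm}

In Theorem~\ref{thm1} the map is given, so there is no perturbation to choose. This causes two difficulties.

First, for typical $\theta$ the large entries occur at deep levels and are tiny compared with the corresponding return times. So one needs compactness of deep renormalizations, with non-degenerate limits. Such a priori bounds were proved for quadratic polynomials by Inou and Shishikura \cite{IS} (high type) and by Dudko and Lyubich \cite{DL} (all rotation numbers). Dudko, Luo and Zhang \cite{DLZ} proved them for polynomials of Zakeri type, where all critical points are attached to the rotating set. We use none of these results. We prove a much weaker compactness statement, which concerns only one level with a large entry, but which holds for every map in Theorem~\ref{thm1}. Its proof rests on counting postcritical points.

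Second, an additional critical point can make the relevant end of the cylinder indifferent, and then there is no lattice. We show that such a critical point is lost in the following renormalizations. So this cannot happen at many consecutive levels, which is the reason for the number $2s+1$ in (\ref{arith}).

Some arithmetic condition is necessary, by \cite{Mc2}. We do not prove that unbounded type alone is sufficient in the generality of Theorem~\ref{thm1}.

The last step of the proof follows \cite{Sh2}, and the maps we renormalize are finite type maps in the sense of Epstein \cite{Ep}. Other borrowed ideas are credited where they are used.

\section{Outline of the proof of Theorem 1}

We write $B(z,r)$ for a Euclidean disk, $\D_r=B(0,r)$, $\C^*=\C\setminus\{0\}$ and $\ee(\zeta)=e^{2\pi i\zeta}$. A map $T$ is a \emph{covering over} $W$ if $T:T^{-1}(W)\to W$ is an unbranched covering. Let $p_n/q_n$ be the convergents of $\theta$, and put
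$$
\beta_n=|q_n\theta-p_n|,\qquad \theta_n=\beta_n/\beta_{n-1}=[a_{n+1},a_{n+2},\dots].
$$
Fix $f$ as in Theorem~\ref{thm1}, and an infinite set of indices $n$ along which $a_{n+1},\dots,a_{n+2s+1}$ all tend to infinity. Limits in $n$ are taken along this set, which we will repeatedly replace by infinite subsets.

\begin{defi}
A \emph{model map} with \emph{marked set} $V$ is a holomorphic map $G:H\to\C$, together with a finite set $V\subset\C^*$, such that
\begin{itemize}
\item[1.] $H$ is a bounded simply connected domain containing $0$,
\item[2.] $G^{-1}(0)=\{0\}$ and $G'(0)\ne0$,
\item[3.] $G$ is a covering over $\C^*\setminus V$.
\end{itemize}
\end{defi}

Since $H$ is bounded, Liouville's theorem shows that $V\neq\emptyset$ and that the covering has degree greater than one. In particular a model map is never the identity near $0$.

\begin{defi}
Let holomorphic maps $G_n$ fixing $0$ converge locally uniformly on $H$ to a model map $G:H\to\C$. The sequence is \emph{admissible of level $k$} if
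\begin{itemize}
\item[1.] $G_n'(0)=e^{\pm2\pi i\theta_{n+k}}$, with a sign independent of $n$,
\item[2.] for each open set $W\Subset H$ we have $\HD(G_n|W)\le\HD(f)$ for all large $n$.
\end{itemize}
\end{defi}

In $\S3$ we collect some standard tools. In $\S4$ we replace $f$ by a premodel, so that Siegel disks and Herman rings, and rational and transcendental maps, can be treated at once. In $\S5$ we describe the implosion of a parabolic point with any number of petals. In $\S6$ we show that if $a_{n+k+1}\to\infty$, then an admissible sequence of level $k$ gives one of level $k+1$, and the number of marked points does not increase.

In $\S7$ we prove Theorem~\ref{thm1}. When the number of marked points stays constant for two steps, the Schwarz lemma produces a repelling end, and hence a lattice of inverse branches. The induction is started by the following statement.

\begin{ml}
There is an admissible sequence of level $1$ whose limit has at most $s$ marked points.
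\end{ml}

It is proved in $\S8$. Put $h=f^{q_{n-1}}$ and $g=f^{q_n}$. There are three ingredients.

The first is a maximal domain, swept out by the flow of the vector field $h(z)-z$. On it $h$ looks like a translation, and $2q_n$ iterates are univalent at the scale of this translation. The quotient by $h$ turns $g$ into a map $G_n$ of a fixed disk, and these maps form a normal family.

The second is a return lemma. It says that an orbit can come back to a fundamental domain of $h$ only at the times allowed by the rotation. So each singular value of $f$ gives at most one marked point, whatever its orbit does.

The third is a counting lemma. The map $g$ has at most $sq_n$ singular values, while the orbit of a fundamental domain has $q_n$ essentially disjoint pieces. So near one piece the singular values are sparse. If $G_n$ tended to the identity, we could continue $g^{-1}$ around them, contradicting maximality.

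\section{Hyperbolic sets and Fatou coordinates}

The first lemma is classical; see \cite{Sh2}.

\begin{lem}\label{ifs}
Let $\chi_1,\dots,\chi_N$ be univalent maps which are defined near a closed disk $\overline B$ and send it to disjoint subsets of $B$. Suppose that $|\chi_i'|\ge\lambda$ on $B$, and that each $\chi_i$ is an inverse branch of a positive iterate of $T$. Then $\HD(T)\ge\log N/\log(1/\lambda)$.
\end{lem}

\begin{defi}
Let $T'$ be holomorphic near a compact set $C\subset\C$, with an indifferent fixed point at $0$. We say that $T'$ is a \emph{return map of $T$ over $C$} if there are a closed subset $\Sigma$ of a Riemann surface and locally univalent maps $\pi,\Xi$ defined near $\Sigma$ such that
\begin{itemize}
\item[1.] for every compact $C'\subset C\setminus\{0\}$, the set $\Sigma\cap\pi^{-1}(C')$ is compact and is mapped onto $C'$,
\item[2.] if $u\in\Sigma$ and $\pi(u),T'(\pi(u))\in C$, then there are $k\ge1$ and a holomorphic germ $R$ at $u$ with $R(u)\in\operatorname{int}\Sigma$, $\pi\circ R=T'\circ\pi$ and $\Xi\circ R=T^k\circ\Xi$.
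\end{itemize}
\end{defi}

\begin{lem}\label{return}
In this situation, every hyperbolic set $\Lambda'\subset C$ of $T'$ has dimension at most $\HD(T)$.
\end{lem}

\begin{proof}
We have $0\notin\Lambda'$, so $\widetilde\Lambda=\Sigma\cap\pi^{-1}(\Lambda')$ is compact. Divide it into finitely many compact pieces $\Lambda_i$, on each of which one pair $(R_i,k_i)$ works and $R_i(\Lambda_i)\subset\widetilde\Lambda$. The union of the sets $T^j(\Xi(\Lambda_i))$, $0\le j<k_i$, is compact and forward invariant, and its dimension is at least that of $\Lambda'$. It is hyperbolic because the derivatives of $\pi$ and $\Xi$ are bounded above and below on $\widetilde\Lambda$.
\end{proof}

For $b\in\C$ let $Q_b=\{u:\Im(u-b)>|\Re(u-b)|\}$. The next lemma is the usual construction of a Fatou coordinate; see \cite{Yo} and \cite{Sh3}. One glues the sides of a vertical strip by $F$, uniformizes, and extends along orbits. The bounds on $\Phi'$ then follow from Koebe's theorem.

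\begin{lem}\label{fatou}
There are absolute constants $\eta_0,C_0>0$ with the following property. Let $F$ be holomorphic on $Q_b$, with $|F(u)-u-1|\le\eta_0$, and with $F(u)-u\to1$ as $\Im u\to\infty$. Then there is a univalent map $\Phi$ on $Q_{b+iC_0}$ such that $\Phi\circ F=\Phi+1$ and $|\Phi'-1|\le1/10$. Moreover $\Phi'(u)\to1$ as $u\to\infty$ with $2|\Re(u-b)|\le\Im(u-b)$.
\end{lem}

\begin{lem}\label{flow}
Let $X$ be a holomorphic vector field with a simple zero of eigenvalue $2\pi i/P$, where $P>0$. Then $\Theta'=X(\Theta)$ has a non-constant $P$-periodic solution on an upper half-plane, which tends to this zero as $\Im u\to\infty$. On any upper half-plane to which the solution extends, $\Theta(u)=\Theta(u')$ implies $u-u'\in P\Z$.
\end{lem}

\begin{proof}
The field is linearizable at the zero. This gives the solution, and the last claim when $\Im u$ and $\Im u'$ are large. If $\Theta(u)=\Theta(u')$, then $\Theta(u+it)=\Theta(u'+it)$ for all $t>0$, by uniqueness of solutions.
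\end{proof}

\section{The premodel $\widehat f$}

Choose an analytic curve $\Gamma$ in the rotation domain which is invariant under $f^p$. Let $\Omega$ be a complementary component of $\Gamma$ which meets the Julia set. Using the linearizing coordinate, glue a round disk conformally to $\Omega$ along $\Gamma$, as in \cite{Sh1}. Identify the resulting sphere with $\widehat\C$ so that the center of the new disk $\Delta$ is $\infty$. Then $\Omega$ is a bounded Jordan domain in $\C$.

Let $\widehat f$ be the rotation on $\overline\Delta$, and let it be $f^p$ on the set of points of $\Omega$ which $f^p$ maps into $\Omega$. It is not defined elsewhere. Its domain $\mathcal U$ is open, and it has the following properties.

\begin{itemize}
\item[(P1)] $\widehat f$ has a Siegel disk with center $\infty$ and rotation number $\pm\theta$. It contains relatively compact invariant disks $\Delta\Subset\Delta_1\Subset\Delta_2$. We have $\widehat f^{-1}(\overline\Delta)=\overline\Delta$, so orbits starting in $\Omega$ stay in $\Omega$ as long as they are defined.
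\item[(P2)] $\widehat f$ is a covering over $\Omega\setminus S$, where $S$ has at most $s$ points. If a disk $B\subset\Omega$ contains at most one point of $S$, then the components of $\widehat f^{-1}(B)$ are simply connected.
\item[(P3)] $\mathcal U$ omits a non-empty open subset of $\Omega$.
\item[(P4)] $\HD(\widehat f)\le\HD(f)$.
\end{itemize}

Here (P2) holds because $\Gamma$ is invariant, so that $\mathcal U\cap\Omega$ is a union of components of $f^{-p}(\Omega)$. Over a disk with one singular value, each component is a logarithmic tract or a disk with at most one critical point. For (P3), note that $\Omega$ meets the Julia set, so some orbit of $f^p$ passes from $\Omega$ to the other side of $\Gamma$. Property (P4) holds because hyperbolic sets of $\widehat f$ lie in $\Omega$.

The \emph{filling} of a closed curve in $\C$ is its union with its bounded complementary components.

\begin{lem}\label{fill}
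There is $\epsilon_0>0$ with the following property. Let $\gamma$ be a closed curve. Suppose that for $0\le k\le k_0$ the curve $\widehat f^k(\gamma)$ is defined and lies in a disk of radius $\epsilon_0$ centered outside $\Delta_1$. Then $\widehat f^{k_0}$ is defined on the filling of $\gamma$ and maps it into the filling of $\widehat f^{k_0}(\gamma)$.
\end{lem}

\begin{proof}
Choose $\epsilon_0$ so that every such disk lies in $\Omega$ and contains at most one point of $S$. By (P2), $\widehat f^k(\gamma)$ lies in a simply connected subset of $\mathcal U\cap\Omega$ for $k<k_0$. Hence so does its filling. Now use the maximum principle and induction.
\end{proof}

\section{Parabolic implosion with several petals}

Let $G(z)=z+cz^{\nu+1}+\cdots$ with $c\ne0$. We recall the local theory; see \cite{Mi} and \cite{Sh3}. There are $\nu$ attracting and $\nu$ repelling petals. We parametrize each attracting petal by a univalent map $\Psi^a$ of a right half-plane, and each repelling petal by a univalent map $\Psi^r$ of a left half-plane, so that
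$$
G\circ\Psi(w)=\Psi(w+1),\qquad \Psi(w)\sim(-\nu cw)^{-1/\nu}.
$$
The quotient of a petal is a cylinder $\C/\Z$. We add its two ends and identify it with $\widehat\C$ by $\ee$. The upper end is then $0$ and the lower end is $\infty$.

If $|\Im w|$ is large, the orbit of $\Psi^r(w)$ stays near $0$ and enters a neighbouring attracting petal. This defines the \emph{horn maps} $E^+$ and $E^-$ near the upper and the lower end of each repelling cylinder. They are local isomorphisms which respect the ends. Each attracting cylinder is the target of exactly one $E^+$ and exactly one $E^-$.

Suppose $G_n\to G$. A \emph{Lavaurs map} is an isomorphism from an attracting cylinder onto a repelling one such that, for each of its lifts $w\mapsto w+\sigma$, there are $k_n\to\infty$ with
$$
G_n^{k_n}(\Psi^a(w))\to\Psi^r(w+\sigma)
$$
locally uniformly where both sides make sense. The intermediate iterates are required to stay in a fixed small disk around $0$.

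For one petal the next lemma is due to Douady, Lavaurs and Shishikura \cite{Do,Sh3}. Several petals were studied by Oudkerk \cite{Ou}. We need a version with no assumption on the other fixed points, so we give a proof.

\begin{lem}\label{implosion}
Let $G_n\to G$ locally uniformly on a domain $H\ni0$, with $G_n(0)=0$, $G_n'(0)=e^{2\pi i/P_n}$ and $P_n\to+\infty$. After passing to a subsequence, the following hold.
\begin{itemize}
\item[1.] There are distinct attracting cylinders $\cC_i$, $i\in\Z/\kappa\Z$, with $1\le\kappa\le\nu$, and Lavaurs maps $L_i$ from $\cC_i$ onto the repelling cylinder whose upper horn map takes values in $\cC_{i+1}$.
\item[2.] Extend the maps $E^+$ to connected domains by following orbits of $G$ in $H$. Put $T_i=E^+\circ L_i$ and $\widehat G=T_\kappa\circ\dots\circ T_1$. Let $\widehat H$ be the component of the domain of $\widehat G$ containing $0$. Then there are maps $\widehat G_n\to\widehat G$ on $\widehat H$, with $\widehat G_n(0)=0$ and $\widehat G_n'(0)=e^{-2\pi iP_n}$. For each compact $C\subset\widehat H$ there is $W\Subset H$ such that, for large $n$, $\widehat G_n$ is a return map of $G_n|W$ over $C$.
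\end{itemize}
\end{lem}

\begin{proof}
\emph{Step 1. The flow.} Put $\xi_n(z)=G_n(z)-z$ and consider Buff's vector field (see \cite{PZ2})
$$
X_n=\xi_n\cdot\frac{\log(1+\xi_n')}{\xi_n'}.
$$
Then $X_n'(0)=2\pi i/P_n$ and $X_n\to X=cz^{\nu+1}+\cdots$. Fix a small $r>0$. In this proof $n$ is large, and $C_1,C_2,\dots$ are independent of $r$ and $n$. On $\D_{2r}$ we have $|X_n'|\le C_1r$. Let $\Theta$ be a non-constant solution of $\Theta'=X_n(\Theta)$ with $|\Theta(u)|\le r$. It extends to $B(u,5)$. Since $\Theta''/\Theta'=X_n'(\Theta)$, the function $|\Theta'|$ varies by at most a factor $2$ on this disk.

Put $z=\Theta(u)$ and $b=\xi_n'(z)$. For $t\in[0,1]$, at the point $z+t\xi_n(z)$ we have
$$
\xi_n=\xi_n(z)\bigl(1+tb+O(|\xi_n(z)|)\bigr),\qquad \xi_n'=b+O(|\xi_n(z)|).
$$
Since $\int_0^1dt/(1+tb)=\log(1+b)/b$, the integral of $dz/X_n$ over the segment $[z,G_n(z)]$ is $1+O(|\xi_n(z)|)$. Therefore
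\begin{equation}\label{buff}
G_n\circ\Theta=\Theta\circ F_n,\qquad |F_n(u)-u-1|\le C_2|\Theta'(u)|.
\end{equation}

Let $\Theta_n$ be the solution given by Lemma~\ref{flow}, on the largest half-plane where $|\Theta_n|<r$. Normalize so that this half-plane is $\{\Im u>0\}$ and $|\Theta_n(0)|=r$. Each line $\Im u=y\ge0$ is mapped onto a Jordan curve in $\overline{\D}_r$ whose unit tangent is $X_n/|X_n|$. Apply Green's formula to this unit vector field. Since $X_n$ has $\nu+1$ zeros near $0$, we get
\begin{equation}\label{length}
\int_0^{P_n}|\Theta_n'(x+iy)|\,dx\le\iint_{\D_r}\Bigl|\frac{X_n'}{X_n}\Bigr|\le C_3r.
\end{equation}
By (\ref{buff}), (\ref{length}) and induction on $j$,
\begin{equation}\label{drift}
|F_n^j(u)-u-j|\le C_4r<\tfrac12\qquad(\Im u\ge1,\ 0\le j\le2P_n).
\end{equation}

\emph{Step 2. The passages away from $0$.} Suppose that $x_n\in\mathbb R$ and $|\Theta_n(x_n)|$ is bounded below. Then a subsequence of $\Theta_n(x_n+\cdot)$ converges to a non-constant solution for $X$ which maps the upper half-plane into $\overline\D_r$. Up to translation there are exactly $\nu$ such solutions, one for each branch of $(-\nu cu)^{-1/\nu}$. Each of them extends to a right and a left half-plane, and maps these onto an attracting and a repelling petal. The errors in (\ref{buff}) are summable along orbits, so the Fatou coordinates of these petals are $u+O(1)$. Following orbits through the upper half-plane gives the horn map $E^+$ between the two petals.

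By Lemma~\ref{flow}, two sequences $x_n$ whose distance modulo $P_n$ tends to infinity give limits with disjoint images. So there are at most $\nu$ mutually distant such sequences. Choose a maximal family
$$
0=x_n^1<\dots<x_n^\kappa<x_n^{\kappa+1}=P_n,\qquad x_n^{i+1}-x_n^i\to\infty.
$$
Let $\cC_i$ be the attracting cylinder belonging to $x_n^i$. By maximality, for each $\epsilon>0$ there is an integer $R$ such that $|\Theta_n|<\epsilon$ on all the intervals $I_n^i=[x_n^i+R,x_n^{i+1}-R]$, for large $n$.

\emph{Step 3. The Lavaurs maps.} Fix $Y>0$ and take $\epsilon$ so small that $|X_n'|\le1/(Y+3)$ on $\D_{3\epsilon}$. Then $\Theta_n$ extends to the rectangle $\Re u\in I_n^i$, $|\Im u|\le Y+3$, and there $|\Theta_n'(x+iy)|\le3|\Theta_n'(x)|$. By (\ref{buff}) and (\ref{length}), an orbit which starts with $|\Im u|\le Y$ satisfies $|F_n^j(u)-u-j|\le C_5r<1$ while its real part stays in $I_n^i$.

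Let $j_n=\lfloor x_n^{i+1}-x_n^i\rfloor$. On the box $R+1<\Re u<2R-2$, $|\Im u|<Y$, the maps
$$
u\mapsto F_n^{j_n-3R}(x_n^i+u)-x_n^{i+1}
$$
stay within distance $2$ of $u-3R$. Any limit commutes with the dynamics. Letting $Y\to\infty$ along a diagonal subsequence, we get a holomorphic map from the whole of $\cC_i$ to the repelling cylinder belonging to $x_n^{i+1}$. Its lift is $w$ plus an entire function with bounded imaginary part, so it is a translation. This is $L_i$.

\emph{Step 4. The return map.} Fix a large $R_1$. If $Y_n\to\infty$ slowly enough, $\Theta_n$ extends with values in $\overline\D_r$ to the cone $Q_{b_n}$, where $b_n=R_1+Y_n-iY_n$. These cones exhaust the half-plane $\Re u+\Im u>R_1$, which corresponds to an attracting petal for $\cC_1$. Let $\Phi_n$ be given by Lemma~\ref{fatou} for $F_n$. Suitably normalized, $\Phi_n$ converges to the Fatou coordinate of this petal. Put $\pi_n=\ee\circ\Phi_n$.

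On a fixed neighbourhood of $0$, define $\widehat G_n$ by
$$
\widehat G_n(\pi_n(u))=\pi_n\bigl(F_n^{\lfloor P_n\rfloor}(u)-P_n\bigr).
$$
This is possible by (\ref{drift}). Letting $\Im u\to\infty$ gives $\widehat G_n(0)=0$ and $\widehat G_n'(0)=e^{-2\pi iP_n}$.

Now let $u$ be bounded, with $\pi_n(u)$ in a compact subset of $\widehat H\setminus\{0\}$. Follow the orbit of $\Theta_n(u)$. It makes $\kappa$ long passages which approximate the maps $L_i$. Each is followed by a \emph{crossing}, of bounded length, which approximates $E^+$. The orbit arrives at a point $\Theta_n(u')$, with $u'$ in a fixed compact part of the cone. Put $\widehat G_n(\pi_n(u))=\pi_n(u')$. A bounded change in the number of iterates moves $u'$ along its $F_n$-orbit, so this is well defined. By (\ref{drift}) it agrees with the first definition when $\Im u$ is large. By construction $\widehat G_n\to\widehat G$ away from $0$, and hence also near $0$. Finally, $\widehat G_n$ is a return map with $\pi=\pi_n$, $\Xi=\Theta_n$, and $\Sigma$ a closed vertical half-strip of width $4$ in the cone.
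\end{proof}

\section{Renormalization of model maps}

Let $G:H\to\C$ be a model map with marked set $V$ and $G'(0)=1$. The \emph{basin} of an attracting petal is the set of points whose orbits stay in $H$ and enter the petal. The \emph{immediate basin} $\mathcal A$ is the component of the basin containing the petal. Let $\cC$ be the cylinder of the petal, and let $V_\cC\subset\cC$ be the projection of $V\cap\mathcal A$.

Consider a horn map $E^\pm$ with target $\cC$. Take the set of $w\in\C$ such that $\Psi^r(w-i)$ lies in the basin for large $i$. Let $\widetilde H^\pm$ be its component containing an upper, respectively a lower, half-plane. On it the lift of $E^\pm$ is
\begin{equation}\label{horn}
E^\pm(w)=(\Psi^a)^{-1}\circ G^{i+l}\circ\Psi^r(w-i)-l\qquad(i,l\text{ large}).
\end{equation}
Let $H^\pm$ be $\widetilde H^\pm/\Z$ with the corresponding end added. The following lemma is essentially in \cite{Ep} and \cite{BE}. We will reuse its proof in $\S8$.

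\begin{lem}\label{hornlem}
The two domains $H^+$ and $H^-$ of a repelling cylinder are simply connected and disjoint. Each $E^\pm$ is a covering over the complement of $V_\cC$ and the two ends. In particular $E^+$ is a model map with marked set $V_\cC$, and $V_\cC\ne\emptyset$.
\end{lem}

\begin{proof}
Since $H$ is simply connected, the maximum principle shows that the filling of a closed curve in a basin lies in that basin. So $\widetilde H^\pm$ is simply connected, and hence so is $H^\pm$. If $\widetilde H^+$ met $\widetilde H^-$, they would belong to the same basin. This basin would contain a closed curve surrounding $0$, and hence $0$ itself, which is absurd.

Write $E=E^\pm$. Let $D\Subset D'$ be disks such that $\overline{D'}$ misses the lift of $V_\cC$. Let $w_0\in\widetilde H^\pm$ with $E(w_0)\in D$. We must find a branch of $E^{-1}$ on $D$ through $w_0$. Fix a large $l$ and pull back $\Psi^a(D'+l)$ along the orbit of $\Psi^r(w_0-i)$. This orbit lies in $\mathcal A$. So the pull backs lie in $\mathcal A$ and miss $V$. Thus $E'(w_0)\neq0$, and we get a univalent branch $\eta$ of $G^{-(i+l)}\circ\Psi^a(\cdot+l)$ on $D'$ with
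$$
\eta(E(w_0))=\Psi^r(w_0-i),\qquad \eta'(E(w_0))=(\Psi^r)'(w_0-i)/E'(w_0).
$$
By Koebe's theorem, $\eta(D)$ lies within distance $C|(\Psi^r)'(w_0-i)|$ of $\Psi^r(w_0-i)$, where $C$ is independent of $i$. For large $i$ the map $\Psi^r$ is univalent on $B(w_0-i,i/2)$. If also $i>8C$, the image of this disk contains $\eta(D)$, by the one-quarter theorem. Then $(\Psi^r)^{-1}\circ\eta+i$ is the required branch.
\end{proof}

\begin{lem}\label{compose}
Let $T:H\to\C$ and $T':H'\to\C$ be model maps with marked sets $V$ and $V'$. Then $T'\circ T$, restricted to the component of $T^{-1}(H')$ containing $0$, is a model map with marked set $V'\cup T'(V\cap H')$.
\end{lem}

\begin{proof}
The component is simply connected by the maximum principle. A disk in $\C^*$ which misses the new marked set lifts univalently under $T'$ to domains in $\C^*\setminus V$. These lift univalently under $T$.
\end{proof}

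\begin{pro}\label{renorm}
Let $G_n\to G$ be admissible of level $k$, and suppose $a_{n+k+1}\to\infty$. Then a subsequence gives an admissible sequence $\widehat G_n\to\widehat G$ of level $k+1$, whose marked set $\widehat V$ satisfies $|\widehat V|\le|V|$. If $|\widehat V|=|V|$, then in the notation of Lemma~\ref{implosion}:
\begin{itemize}
\item[1.] every point of $V$ lies in an immediate basin of $G$,
\item[2.] $\kappa=\nu$,
\item[3.] $V_{\cC_i}$ lies in the domain of $T_i$ for $2\le i\le\nu$, and $V_{\cC_1}\subset\widehat V$.
\end{itemize}
\end{pro}

\begin{proof}
Conjugating by $z\mapsto\bar z$ if necessary, we may apply Lemma~\ref{implosion} with $P_n=1/\theta_{n+k}=a_{n+k+1}+\theta_{n+k+1}$. By Lemma~\ref{hornlem}, each $T_i$ is a model map with marked set $V_{\cC_{i+1}}$. By Lemma~\ref{compose}, $\widehat G$ is a model map, and by Lemma~\ref{return} the new sequence is admissible. Moreover
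$$
|\widehat V|\le\sum_{i=1}^\kappa|V_{\cC_i}|\le\sum_{\text{all }\cC}|V_\cC|\le|V|.
$$
Equality in the three places gives 3, 2 and 1 respectively. For 2 we use that no $V_\cC$ is empty.
\end{proof}

\section{Proof of the Main Theorem}

In this section we assume the Main Lemma. Applying Proposition~\ref{renorm} $2s$ times, we get admissible sequences of levels $1,\dots,2s+1$. The numbers of marked points satisfy
$$
s\ge m_1\ge m_2\ge\dots\ge m_{2s+1}\ge1.
$$
So $m_k=m_{k+1}=m_{k+2}$ for some $k$. Let $G_n\to G$ be the sequence of level $k$, with $G:H\to\C$. We keep the notation of $\S5$ and $\S6$ for it.

Since $m_k=m_{k+1}$, the three conclusions of Proposition~\ref{renorm} hold. In particular the $L_i$ give a bijection between all attracting and all repelling cylinders. Put $H_i^\pm=L_i^{-1}(H^\pm)\subset\cC_i$. Since $m_{k+1}=m_{k+2}$, the set $\widehat V$ lies in the immediate basins of $\widehat G$, and hence in $H_1^+$. Therefore
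\begin{equation}\label{inside}
V_{\cC_i}\subset H_i^+\qquad\text{for every }i.
\end{equation}

The next lemma says that the lower ends are repelling. Its proof is close to the estimates of the iterative residue in \cite{Be} and \cite{BE}. Let $\mathcal Q_R$ be the square $R\le\Re w\le2R$, $-2R\le\Im w\le-R$.

\begin{lem}\label{lattice}
Let $x_0$ be a point of a repelling petal whose projection to the cylinder is not in $H^+$. Then there are a closed disk $\overline B$ centered at $x_0$, an attracting petal $\Psi^a$, and $c_0>0$ with the following property. For every large $R$ there are at least $c_0R^2$ univalent maps $\phi_j$, defined near $\overline B$, such that
\begin{itemize}
\item[1.] the sets $\phi_j(\overline B)$ are disjoint subsets of $\mathcal Q_R$, and $|\phi_j'|\ge c_0$,
\item[2.] each $\Psi^a\circ\phi_j$ is a limit of inverse branches of iterates of $G_n$, along orbits in a compact subset of $H$ independent of $n$.
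\end{itemize}
\end{lem}

\begin{proof}
By (\ref{inside}) there is a closed Jordan disk in $H_i^+$ whose interior contains $V_{\cC_i}$ and the upper end. Let $D_i$ be its complement in the sphere $\cC_i$. By Lemma~\ref{hornlem} we have $H_i^-\Subset D_i$.

The map $E^-\circ L_i$ sends $H_i^-$ to some $\cC_{i'}$, and $i\mapsto i'$ is a permutation. The disk $D_{i'}$ contains no marked point, and the map is a local isomorphism at the lower end. So it has a univalent inverse branch $D_{i'}\to H_i^-$ which respects the lower ends. A composition $\phi$ of these branches maps $D_i$ into a compact subset of itself. By the Schwarz lemma, the lower end is an attracting fixed point of $\phi$. Koenigs' linearization is then univalent on all of $D_i$.

Lift to the Fatou plane. We get a univalent map $\ell$ on the lift of $D_i$, and $\omega\in\C$ with $\Im\omega<0$. They satisfy $\ell(w+1)=\ell(w)+1$ and $\ell(w)-w\to0$ as $\Im w\to-\infty$, and the lifts of $\phi^m$ are
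\begin{equation}\label{lat}
\ell^{-1}(\ell+m\omega+m'),\qquad m\ge0,\ m'\in\Z.
\end{equation}

Choose $i$ so that $L_i$ maps onto the cylinder of $x_0$. The preimage under $L_i$ of the projection of $x_0$ is outside $H_i^+$, so it is in $D_i$. Let $\phi_0$ be a lift of $L_i^{-1}\circ(\Psi^r)^{-1}$ near $x_0$. Take $B$ so small that $\ell\circ\phi_0$ embeds a neighbourhood of $\overline B$ in the torus $\C/(\Z+\omega\Z)$. Compose $\phi_0$ with those maps (\ref{lat}) which send $\phi_0(\overline B)$ into $\mathcal Q_R$. This gives assertion 1. The inverse of each $\Psi^a\circ\phi_j$ is a finite composition of lifted Lavaurs maps and iterates of $G$. This gives assertion 2.
\end{proof}

\begin{lem}\label{tract}
There is a univalent map $\tau$ from an upper half-plane into $H$ with $G\circ\tau=\ee$. Every accumulation point $x$ of $\tau(\zeta)$ as $\Im\zeta\to\infty$ lies in $\partial H$. Near such a point $x$ there is a univalent inverse branch $\psi$ of an iterate of $G$, with $\psi(x)$ in any prescribed neighbourhood of $0$ and in a repelling petal.
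\end{lem}

\begin{proof}
The covering $G$ has degree greater than one. So over a small punctured disk around $0$ it has a component other than the punctured neighbourhood of $0$. If this component had finite degree, it would be a punctured disk. The puncture would belong to $H$, as $H$ is bounded and simply connected, and it would be a second zero of $G$. So the component is a universal covering, which gives $\tau$. An accumulation point in $H$ would also be a second zero.

By Proposition~\ref{renorm}, all marked points converge to $0$ under iteration. So the union $\Pi$ of $\{0\}$ and their orbits is a countable compact subset of $H$. Choose a simply connected domain in $\C\setminus\Pi$ which contains $x$ and a point of a repelling petal. The iterates of the local inverse of $G$ at the latter point extend to this domain. They are bounded and tend to $0$ on an open subset, so they tend to $0$ at $x$. A backward orbit which converges to $0$ eventually lies in a repelling petal.
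\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm1}]
For each attracting petal fix a branch $\zeta(w)=\frac1{2\pi i}\log\Psi^a(w)$. On $\mathcal Q_R$ we have
$$
|\zeta'|\asymp1/R,\qquad \Re\zeta=O(1),\qquad \Im\zeta=\frac{\log R}{2\pi\nu}+O(1).
$$
Since $\tau$ is bounded and univalent, the estimates of Cauchy and Koebe give
$$
c/\log^3R\le|\tau'|\le C/\log R
$$
on a convex set containing these points. So along some sequence $R\to\infty$, the sets $\tau(\zeta(\mathcal Q_R))$ converge to a point $x\in\partial H$. The images $\zeta(\mathcal Q_R)$ for the different petals are within bounded distance of each other. Hence the same sequence and the same $x$ serve for all petals.

Let $\psi$ be given by Lemma~\ref{tract}, and put $x_0=\psi(x)$. The orbit of $x_0$ leaves $H$, so its projection is not in $H^+$. Apply Lemma~\ref{lattice} and put
$$
\chi_j=\psi\circ\tau\circ\zeta\circ\phi_j.
$$
For large $R$ in our sequence, these are at least $c_0R^2$ univalent maps which send $\overline B$ to disjoint subsets of $B$. They satisfy $|\chi_j'|\ge c/(R\log^3R)$. Since $G\circ\tau\circ\zeta=\Psi^a$, each $\chi_j$ is a limit of inverse branches of iterates of $G_n$, along orbits in a fixed $W\Subset H$. By Lemma~\ref{ifs} and admissibility, for large $n$,
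$$
\HD(f)\ge\HD(G_n|W)\ge\frac{\log(c_0R^2)}{\log(CR\log^3R)}.
$$
Letting $R\to\infty$ gives $\HD(f)=2$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm2}]
By ergodicity of the Gauss map, every finite word occurs infinitely often in the continued fraction of almost every $\theta$. So (\ref{arith}) holds for all $s$ at once. Continuity follows from the lower semicontinuity of $\HD$. The three listed functions have Siegel disks for almost every $\theta$, by Siegel's theorem.
\end{proof}

\section{Proof of the Main Lemma}

In this section $f$ denotes the premodel $\widehat f$, and $n$ is large. Put
$$
q=q_n,\quad q'=q_{n-1},\quad g=f^q,\quad h=f^{q'},\quad P=1/\beta_{n-1},\quad d(z)=|h(z)-z|.
$$
We have $f(z)\sim\lambda z$ at $\infty$. Passing to a subsequence, and conjugating by $z\mapsto\bar z$ if necessary, we may assume $\lambda^{q'}=e^{-2\pi i/P}$. Define $t_k\in\mathbb R/P\Z$ by $\lambda^k=e^{-2\pi it_k/P}$. Then $t_{q'}=1$ and $t_q=-\theta_n$. The distance from $t_k$ to $0$ is $\|k\theta\|/\beta_{n-1}$, where $\|\cdot\|$ is the distance to $\Z$.

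\subsection{Good points and the chart $\Xi_n$}

Fix large absolute constants $A$ and $M$.

\begin{defi}
A point $z\in\C$ is \emph{good} if $d(z)>0$, $|h'(z)-1|<1/M$, and $f^{2q}$ is defined and injective on a neighbourhood of the closure of $B(z,Md(z))$.
\end{defi}

Good points form an open set. On $\Delta_2$ we have $h'\to1$ and $d(z)=o(1+|z|)$ uniformly. So all finite points of $\Delta_2$ are good.

Consider the vector field $X(z)=\gamma_n(h(z)-z)$. Here $\gamma_n\to1$ is chosen so that the eigenvalue of $X$ at $\infty$ is $2\pi i/P$. Let $\Theta_n$ be the solution given by Lemma~\ref{flow}, on the largest upper half-plane where it exists and takes good values. This is not the whole plane. Otherwise $\Theta_n$ would induce a univalent map of $\C$ into $\mathcal U$, contradicting (P3) by Liouville's theorem.

If $z$ is good, then $|h'-1|=O(1/M)$ on $B(z,10d(z))$, by Koebe's theorem. So $\Theta_n$ extends to a half-plane which is larger by $1$, and
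$$
h\circ\Theta_n=\Theta_n\circ F,\qquad |F(u)-u-1|\le\eta_0,
$$
with $F(u)-u\to1$ as $\Im u\to\infty$. By maximality and periodicity, some point of the boundary line is mapped to a point $z_*$ which is not good. Normalize so that the half-plane is $\{\Im u>0\}$ and $\Theta_n(0)=z_*$. We have $|h'(z_*)-1|\le1/M$ by continuity, and $|\Theta_n''/\Theta_n'|\le2/M$ on the half-plane. In particular $d(z_*)>0$.

For $t>0$ let $\St_t=\{|\Re\zeta|<t,\ \Im\zeta>-t\}$. Apply Lemma~\ref{fatou} to $F$ on $Q_0$. For a large constant $C_1=C_1(A)$, the map
$$
\Xi_n(\zeta)=\Theta_n\circ\Phi^{-1}\bigl(\zeta+\Phi(iC_1)\bigr)
$$
is defined on $\St_A$. It takes good values and satisfies $h\circ\Xi_n(\zeta)=\Xi_n(\zeta+1)$. It is univalent, because $\Theta_n$ is injective modulo $P$, $|\Phi'-1|\le1/10$ and $P\to\infty$. Moreover
\begin{equation}\label{base}
d(\Xi_n(0))\asymp d(z_*),\qquad |\Xi_n(0)-z_*|\le Cd(z_*).
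\end{equation}

Call a map \emph{nearly affine} on a disk if the ratio of its derivatives at any two points is within $10^{-4}$ of $1$. By Koebe's theorem and the choice of $A$ and $M$, the map $\Xi_n$ is nearly affine on $B(\zeta,10)$ for $\zeta\in\St_{20}$. For $k\le2q$, the map $f^k$ is nearly affine on $B(z,20d(z))$ whenever $z$ is good.

\subsection{The return lemma}

\begin{lem}\label{ret}
Let $0\le k\le q$.
\begin{itemize}
\item[1.] Suppose $f^k(\Xi_n(\zeta_0))=\Xi_n(\zeta_0')$ with $\zeta_0,\zeta_0'\in\St_{10}$. Then there are a real number $t\equiv t_k\pmod P$ and a holomorphic map $K$ on $\{\Im\zeta>-10\}$ such that
$$
K(\zeta_0)=\zeta_0',\qquad K(\zeta+1)=K(\zeta)+1,\qquad |K(\zeta)-\zeta-t|\le1/50,
$$
and $K(\zeta)-\zeta\to t$ as $\Im\zeta\to\infty$. We have $f^k\circ\Xi_n=\Xi_n\circ K$ at all $\zeta\in\St_{10}$ with $K(\zeta)\in\St_{20}$.
\item[2.] Conversely, such a map $K$ exists for every $t\equiv t_k\pmod P$ with $|t|\le2$.
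\end{itemize}
\end{lem}

\begin{proof}
Suppose $f^k(\Xi_n(\zeta))=\Xi_n(\zeta')$ with $\zeta,\zeta'\in\St_{20}$. Since $f^k$ commutes with $h$, it also sends $\Xi_n(\zeta+1)$ to $\Xi_n(\zeta'+1)$. The maps involved are nearly affine. So $K=\Xi_n^{-1}\circ f^k\circ\Xi_n$ is defined on $B(\zeta,3)$, commutes with translation by $1$, and satisfies $|K'-1|<1/100$.

Thus $K-\mathrm{id}$ extends periodically to a horizontal band. On each horizontal line it is within $1/100$ of its mean, and by Cauchy's theorem the mean is independent of the line. Hence, as $\zeta$ moves vertically, $K(\zeta)-\zeta$ stays within $1/50$ of its initial value. So $K(\zeta)$ stays in $\St_{20}$, and the local argument continues $K$ to the whole half-plane. At infinity $K-\mathrm{id}$ tends to its mean $t$.

As $\Im u\to\infty$ we have $f^k(\Theta_n(u))=\Theta_n(u+t_k+o(1))$ and $\Phi'\to1$. So $t\equiv t_k$. The same asymptotic formula provides a starting pair $\zeta_0,\zeta_0'$ in part 2.
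\end{proof}

Let $\widetilde G_n$ be the map $K$ for $k=q$ and $t=-\theta_n$. It descends to a holomorphic map $G_n$ near $\overline\D_1$, with
$$
G_n\circ\ee=\ee\circ\widetilde G_n,\qquad G_n(0)=0,\qquad G_n'(0)=e^{-2\pi i\theta_n}.
$$
After passing to a subsequence, $\widetilde G_n\to\widetilde G$ and $G_n\to G$, with $G'(0)=1$.

For $0\le j\le q$ put $z_j=f^j(\Xi_n(0))$, $d_j=d(z_j)$ and $B_j=B(z_j,d_j)$. The map $f^j\circ\Xi_n$ is close to an affine map with derivative of modulus $d_j$. In particular $B_j\subset f^j(\Xi_n(B(0,2)))$, and $f^j\circ\Xi_n$ conjugates $\widetilde G_n$ to $g$ there. So $|g-\mathrm{id}|\le d_j/4$ on $B_j$.

Suppose $f^{j+k}(\Xi_n(\zeta))=f^j(\Xi_n(\zeta'))$ with $|\zeta|,|\zeta'|<2$ and $0\le j,k\le q$. Applying $f^{q-j}$ gives $f^k(\Xi_n(\widetilde G_n\zeta))=\Xi_n(\widetilde G_n\zeta')$. So by Lemma~\ref{ret},
\begin{equation}\label{close}
\|k\theta\|\le5\beta_{n-1}.
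\end{equation}
The points $k\theta$, $0\le k<q$, are $\beta_{n-1}$-separated modulo $1$. Hence
\begin{equation}\label{overlap}
\text{no point lies in more than $11$ of the disks }B_0,\dots,B_{q-1}.
\end{equation}

\begin{lem}\label{small}
Let $C\subset\St_{10}$ be compact. The sets $f^k(\Xi_n(C))$, $0\le k\le2q$, have diameters tending to $0$ uniformly in $k$, and they accumulate only outside $\Delta_1$.
\end{lem}

\begin{proof}
The point $z_*$ is not good, so $z_*\notin\Delta_2$. By (\ref{base}), $|z_q-z_*|\le Cd_q$. If $z_q\in\Delta_1$, then $d_q=o(1+|z_q|)$, which would force $z_*\in\Delta_2$. So $z_q\notin\Delta_1$, and by invariance no $z_j$ lies in $\Delta_1$.

We claim that $\max_jd_j\to0$. If not, there are indices $j_n$ such that, along a subsequence, $x_n=z_{j_n}$ converges and $d_{j_n}\to D>0$. Here $D<\infty$ by (P3), because $B_{j_n}\subset\mathcal U$. Fix a large $m$ in this subsequence. For all later $n$, the point $x_n$ lies in the disk $B_{j_m}$ of level $m$. So $|f^{q_m}(x_n)-x_n|\le D/2$, and $f^{q_m}(x_n)$ lies in the disk $B_{j_n}$ of level $n$. By (\ref{close}), $\|q_m\theta\|\le5\beta_{n-1}$. This is false for large $n$.

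So the lemma holds for $C=\overline{B(0,2)}$ and $k\le q$. Using $g\circ\Xi_n=\Xi_n\circ\widetilde G_n$, it holds for $C=\overline{B(0,1)}$ and $k\le2q$. By Koebe's theorem, $\Xi_n$ maps each compact subset of $\St_{10}$ into $\Omega$ for large $n$. By (P1) the maps $f^k\circ\Xi_n$ are then uniformly bounded there, and Vitali's theorem finishes the proof.
\end{proof}

\subsection{The counting lemma}

Let $Z_n$ be the set of all points $f^k(v)$ with $v\in S$ and $0\le k<q$ which are defined. It has at most $sq$ points, and $g$ is a covering over $\Omega\setminus Z_n$. The next lemma is a variant of a lemma of Benjamini and Schramm \cite{BS}.

\begin{lem}\label{count}
Let $R>1$ and $0<\eta<1/2$. There is $0\le j<q$ such that $Z_n\cap B(z_j,Rd_j)$ can be covered by $C(s)R^2\log(1/\eta)$ disks of radius $\eta d_j$.
\end{lem}

\begin{proof}
Choose increasing sets $N_k\subset Z_n$, $k\in\Z$, such that $N_k$ is a maximal $2^{-k}$-separated subset. For $x\in Z_n$ let $\sigma(x)$ be the supremum of $2^{-k}$ over all $k$ with $x\in N_k$. The set $Z_n\cap B(z_j,Rd_j)$ is covered by the disks of radius $\eta d_j$ around those $x\in Z_n\cap B(z_j,2Rd_j)$ which satisfy $\sigma(x)\ge\eta d_j/2$.

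At most $CR^2$ of these points have $\sigma(x)>d_j$. Let $n_j$ be the number of the others. If a given $x$ is counted in $n_j$, then $\sigma(x)\le d_j\le2\sigma(x)/\eta$ and $|z_j-x|\le2Rd_j$. By (\ref{overlap}) and comparison of areas, this happens for at most $CR^2$ indices $j$ in each dyadic range of $d_j$. So
$$
\sum_{j<q}n_j\le sq\cdot CR^2\log(1/\eta).
$$
Take $j$ for which $n_j$ is smallest.
\end{proof}

\subsection{The limit is not the identity}

\begin{lem}\label{nonid}
$G\ne\mathrm{id}$.
\end{lem}

\begin{proof}
Suppose $G=\mathrm{id}$. Fix a large $R$. Choose $\eta$ so small that the doubled disks in Lemma~\ref{count} have total diameter less than $d_j/10$. Let $j=j_n$ be the index given by that lemma. Then there are a circle centered at $z_j$, with radius between $Rd_j/2$ and $3Rd_j/4$, and a horizontal segment joining $B(z_j,d_j/4)$ to this circle, both at distance at least $\eta d_j$ from $Z_n$. By Lemma~\ref{small} their $\eta d_j$-neighbourhoods lie in $\Omega$.

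Use the coordinate $(z-z_j)/d_j$, and pass to a subsequence so that the segment and the circle converge. Since $\widetilde G_n\to\mathrm{id}$, the map $g$ tends to the identity on $B_j$. Continue its inverse along the segment and then once around the circle, through a chain of disks of radius $\eta$. By Koebe's theorem and Vitali's theorem, these branches converge to the identity on every disk of the chain. Two inverse branches of $g$ which are close to the identity on the same disk have overlapping images, so they coincide. Hence the circle lifts to a Jordan curve $\gamma$ close to it.

The intermediate branches $f^k\circ g^{-1}$, $0\le k\le q$, take values in the bounded set $\Omega$. By Lemma~\ref{small}, their limits on the first disk of the chain are constants outside $\Delta_1$. So the same is true along the whole chain, and Lemma~\ref{fill} applies to $\gamma$. Thus $g$ is holomorphic inside $\gamma$. By the maximum principle it tends to the identity there.

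It follows that $f^{3q}=g^3$ is defined and injective on $B(z_j,Rd_j/3)$ for large $n$. The derivative of $f^{q-j}$ at $z_j$ has modulus close to $d_q/d_j$. By the one-quarter theorem, $f^{2q}$ is therefore defined and injective on $B(z_q,Rd_q/15)$. Since $R$ was arbitrary, (\ref{base}) gives a subsequence and $R_n\to\infty$ such that $f^{2q}$ is univalent on $B(z_*,R_nd(z_*))$.

The point $z_*$ is not good, so we must have $|h'(z_*)-1|=1/M$. In the coordinate $(z-z_*)/d(z_*)$, a subsequence of the maps $h$ converges to an affine map $w\mapsto aw+b$, with $|a-1|=1/M$ and $|b|=1$. The solutions $\Theta_n$ then converge to
$$
b\,(e^{(a-1)u}-1)/(a-1).
$$
This function is not injective on the upper half-plane. But $\Theta_n$ is injective modulo $P$, and $P\to\infty$. This contradicts Hurwitz's theorem.
\end{proof}

\subsection{The horn maps of $G$}

By Lemma~\ref{nonid}, $G$ is a parabolic germ. It is only defined locally, but we now show that its horn maps extend globally. Lift the petals by $\ee$ to the region $|\Re\zeta|<3$, $\Im\zeta>0$.

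We first define the marked points. Let $v\in S$. Suppose that along some subsequence
\begin{equation}\label{visit}
f^{k_n}(v)=\Xi_n(\zeta_n),\qquad k_n=O(q_n),
\end{equation}
where $\zeta_n$ converges to a point of a lifted attracting petal. Then pass to this subsequence, and mark the projection of the limit in the attracting cylinder. Do this for each $v\in S$ in turn. We get a set $V$ of at most $s$ points in the union of the attracting cylinders.

\begin{lem}\label{unique}
Along any further subsequence, every limit as in (\ref{visit}) projects to a point of $V$.
\end{lem}

\begin{proof}
If there is such a limit for $v$, then $v$ gave a marked point. Compare the two sequences $(k_n,\zeta_n)$ and $(k_n',\zeta_n')$, labelled so that $k_n\le k_n'$. Write $k_n'-k_n=b_0q+k$ with $0\le k<q$. We may assume that $b_0$ is constant. Then $f^k$ maps $\Xi_n(\widetilde G_n^{b_0}\zeta_n)$ to $\Xi_n(\zeta_n')$. Let $K$ and $t$ be given by Lemma~\ref{ret}, so that $|t|\le7$.

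Neighbouring points among the $k\theta$, $0\le k<q$, have indices differing by $\pm q'$ modulo $q$. So $k=aq'+bq$ with bounded integers $a,b$, and $t=a-b\theta_n$. Near $i\infty$, both $K$ and $\widetilde G_n^b+a$ are lifts of the germ $f^k=h^a\circ g^b$ at $\infty$, with the same asymptotic translation. So they are equal, and by analytic continuation
$$
\zeta_n'=\widetilde G_n^{b+b_0}(\zeta_n)+a.
$$
In the limit, the two points project to the same orbit of $G$.
\end{proof}

\begin{lem}\label{global}
Each horn map $E^+$ of $G$ extends to a model map whose marked set is the part of $V$ in its target cylinder. The extension is the limit of the maps (\ref{approx}) below. The same holds for $E^-$, with the two ends exchanged.
\end{lem}

\begin{proof}
We treat $E^+$. Let $\psi^r$ be the parametrization of a lifted repelling petal. Let $\psi^a$ be that of the lifted attracting petal which its orbits enter when $\Im w$ is large and positive. Put $\Psi_n^r=\Xi_n\circ\psi^r$ and $\Psi_n^a=\Xi_n\circ\psi^a$. These maps are univalent. Consider the set of $w\in\C$ near which, for some $i$ and $l$, the maps
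\begin{equation}\label{approx}
E_n(w)=(\Psi_n^a)^{-1}\circ g^{i+l}\circ\Psi_n^r(w-i)-l
\end{equation}
are defined for large $n$ and converge uniformly. Since $\widetilde G_n\to\widetilde G$, we may increase $i$ and $l$ without changing the limit $E$. The set is open and invariant under integer translations. It contains an upper half-plane, on which $E$ is the lift of $E^+$. Let $\widetilde H$ be the component containing this half-plane.

The domain $\widetilde H$ misses a lower half-plane. Indeed, the corresponding orbits of $\widetilde G$ enter a different lifted attracting petal, even when $\nu=1$, and $\Xi_n$ is injective.

Next, $\widetilde H$ is simply connected. Let $\gamma\subset\widetilde H$ be a Jordan curve. Choose a domain $W\Subset\widetilde H$ which contains $\gamma$ and meets the upper half-plane above. Choose $i$ and $l$ valid on $\overline W$. The maps $f^k\circ\Psi_n^r(\cdot-i)$, $0\le k\le(i+l)q$, send $W$ into $\Omega$. By Lemma~\ref{small}, their limits on the part of $W$ in the half-plane are constants outside $\Delta_1$. By Vitali's theorem the same holds on $\gamma$. So by Lemma~\ref{fill} the maps $E_n$ are defined inside $\gamma$, and by the maximum principle they converge there.

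Finally we prove the covering property. Let $D\Subset D'$ be disks such that $\overline{D'}$ misses the lift of $V$, and let $E(w_0)\in D$. Fix a large $l$. By Lemma~\ref{unique}, for each fixed $i$ and all large $n$, the domain $\Psi_n^a(D'+l)$ contains no point $f^k(v)$ with $v\in S$ and $k<(i+l)q$. It lies in $\Omega$ by Lemma~\ref{small}. So by (P2) all branches of $g^{-(i+l)}$ on it are univalent. In particular $E'(w_0)\ne0$, by Hurwitz's theorem.

Now repeat the last paragraph of the proof of Lemma~\ref{hornlem}, with $g$, $\Psi_n^r$ and $\Psi_n^a$ in place of $G$, $\Psi^r$ and $\Psi^a$. The constant $C$ there is independent of $i$ and of large $n$. For a suitable fixed $i$ we get uniformly bounded branches of $E_n^{-1}$ on $D$. They converge near $E(w_0)$, and hence on $D$. The limit is a branch of $E^{-1}$ through $w_0$ with values in $\widetilde H$.

So $E$ descends to a model map on $\widetilde H/\Z$ with the upper end added.
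\end{proof}

\subsection{End of the proof}

Apply Lemma~\ref{implosion} to the complex conjugates of the maps $G_n\to G$, with $P_n=1/\theta_n$. Define $\widehat G$ using the extensions of the horn maps given by Lemma~\ref{global}. By Lemma~\ref{compose} it is a model map with at most $|V|\le s$ marked points.

In Step 4 of the proof of Lemma~\ref{implosion}, the crossings were bounded iterates of $G_n$. Replace them by the maps $\ee\circ\Xi_n^{-1}\circ g^{i+l}\circ\Xi_n$ from (\ref{approx}). These agree with $G_n^{i+l}$ near the end of the cylinder, they commute with $G_n$, and they approximate the extended horn maps. So Step 4 applies without change. It gives maps $\widehat G_n\to\widehat G$ on the domain of $\widehat G$, with multipliers $e^{\pm2\pi i\theta_{n+1}}$.

It remains to check that $\widehat G_n$ is a return map of $f$ over compact sets. By Lemma~\ref{ret}, the positive iterates $f^q$, $f^{q+q'}$ and $f^{q-q'}$ act in the chart $\Xi_n$ as $\widetilde G_n$, $\widetilde G_n+1$ and $\widetilde G_n-1$. Hence every long orbit segment of $G_n$ in $\D_1\setminus\{0\}$ lifts to a forward orbit segment of $f$. The lifts of its two endpoints can be prescribed arbitrarily in the strip $|\Re\zeta|\le3$. The crossings are iterates of $g$ between such lifts.

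So we may take for $\Sigma$ the set of pairs $(u,\zeta)$, where $u$ is in the half-strip of Step 4, $|\Re\zeta|\le1$, and $\ee(\zeta)$ is the point of $\D_1$ corresponding to $u$. The two maps are $\pi_n(u)$ and $\Xi_n(\zeta)$. By Lemma~\ref{return} and (P4), the sequence $\widehat G_n$ is admissible of level $1$. This proves the Main Lemma, and with it Theorems~\ref{thm1} and~\ref{thm2}. \qed

\begin{thebibliography}{DLZ}

\bibitem[BS]{BS} I. Benjamini and O. Schramm, \emph{Recurrence of distributional limits of finite planar graphs}, Electron. J. Probab. 6 (2001), no. 23.

\bibitem[Be]{Be} W. Bergweiler, \emph{On the number of critical points in parabolic basins}, Ergodic Theory Dynam. Systems 22 (2002), 655--669.

\bibitem[BE]{BE} X. Buff and A. Epstein, \emph{A parabolic Pommerenke--Levin--Yoccoz inequality}, Fund. Math. 172 (2002), 249--289.

\bibitem[CDY]{CDY} D. Cheraghi, A. DeZotti and F. Yang, \emph{Dimension paradox of irrationally indifferent attractors}, preprint, 2020.

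\bibitem[Do]{Do} A. Douady, \emph{Does a Julia set depend continuously on the polynomial?}, Proc. Sympos. Appl. Math. 49 (1994), 91--138.

\bibitem[DLZ]{DLZ} D. Dudko, Y. Luo and R. Zhang, \emph{Multicritical pseudo-Siegel bounds and the optimality of the Brjuno condition for all neutral polynomials}, arXiv:2610.37468.

\bibitem[DL]{DL} D. Dudko and M. Lyubich, \emph{Uniform a priori bounds for neutral renormalization}, preprint, 2022.

\bibitem[Ep]{Ep} A. Epstein, \emph{Towers of finite type complex analytic maps}, Ph.D. thesis, CUNY, 1993.

\bibitem[IS]{IS} H. Inou and M. Shishikura, \emph{The renormalization for parabolic fixed points and their perturbation}, preprint, 2006.

\bibitem[Mc1]{Mc1} C. McMullen, \emph{Area and Hausdorff dimension of Julia sets of entire functions}, Trans. Amer. Math. Soc. 300 (1987), 329--342.

\bibitem[Mc2]{Mc2} C. McMullen, \emph{Self-similarity of Siegel disks and Hausdorff dimension of Julia sets}, Acta Math. 180 (1998), 247--292.

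\bibitem[Mi]{Mi} J. Milnor, \emph{Dynamics in one complex variable}, third edition, Princeton University Press, 2006.

\bibitem[Ou]{Ou} R. Oudkerk, \emph{The parabolic implosion for $f_0(z)=z+z^{\nu+1}+O(z^{\nu+2})$}, Ph.D. thesis, University of Warwick, 1999.

\bibitem[PZ1]{PZ1} C. L. Petersen and S. Zakeri, \emph{On the Julia set of a typical quadratic polynomial with a Siegel disk}, Ann. of Math. 159 (2004), 1--52.

\bibitem[PZ2]{PZ2} C. L. Petersen and S. Zakeri, \emph{Buff forms and invariant curves of near-parabolic maps}, preprint.

\bibitem[Sh1]{Sh1} M. Shishikura, \emph{On the quasiconformal surgery of rational functions}, Ann. Sci. \'Ecole Norm. Sup. 20 (1987), 1--29.

\bibitem[Sh2]{Sh2} M. Shishikura, \emph{The Hausdorff dimension of the boundary of the Mandelbrot set and Julia sets}, Ann. of Math. 147 (1998), 225--267.

\bibitem[Sh3]{Sh3} M. Shishikura, \emph{Bifurcation of parabolic fixed points}, in: The Mandelbrot set, theme and variations, London Math. Soc. Lecture Note Ser. 274, 2000, 325--363.

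\bibitem[Yo]{Yo} J.-C. Yoccoz, \emph{Petits diviseurs en dimension 1}, Ast\'erisque 231 (1995).

\bibitem[Zh1]{Zh1} G. Zhang, \emph{On David type Siegel disks of the sine family}, arXiv:0812.0431.

\bibitem[Zh2]{Zh2} G. Zhang, \emph{Polynomial Siegel disks are typically Jordan domains}, arXiv:1208.1881.

\end{thebibliography}

\end{document}
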